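\documentclass{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lat}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Alat}{\mathsf{A}}
\newcommand{\Elat}{\mathsf{E}}
\newcommand{\Lam}{\mathsf{\Lambda}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Min}{Min}

\title[Lattice packing in dimension 9]{The lattice packing problem in dimension 9 by reduction to dimension 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2025, Dutour Sikiri\'c and van Woerden proved that the laminated lattice $\Lam_9$ is the unique densest lattice packing in dimension $9$. Their proof enumerates more than two billion perfect lattices.

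We give a short proof of this result that involves no computation in dimension $9$. Its only computational input is one inequality from the classification of perfect forms in dimension $8$, published in 2007. That inequality makes the densest hyperplane section of an optimal lattice a deformation of $\Elat_8$, and an averaging argument in a single Delaunay cell shows that the deformation is trivial. We do not recover the number of perfect or extreme lattices in dimension $9$.
\end{abstract}

\maketitle

\section{Introduction}

The lattice packing problem asks for the densest packing of equal balls in $\RR^d$ whose centers form a lattice, or equivalently for the Hermite constant $\gamma_d$. The cases $d\le 8$ go back to Lagrange, Gauss, Korkine and Zolotarev, and Blichfeldt (see~\cite{CS,Mar}), and the case $d=24$ is due to Cohn and Kumar~\cite{CK}.

In dimension $9$ the natural candidate is the laminated lattice $\Lam_9$, a stack of copies of $\Elat_8$. Chaundy~\cite{Cha} argued for its optimality in 1946, but without justifying that an optimal lattice has an optimal hyperplane section. General bounds do not settle the question. Mordell's inequality~\cite{Mor} gives only $\gamma_9\le 2^{8/7}$, and the recent bounds of Zubrilina~\cite{Zub} are not sharp in this dimension either.

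The problem was solved by Dutour Sikiri\'c and van Woerden~\cite{DW}, who ran Voronoi's algorithm to completion at a cost of over two million core hours. Their Theorem~1 says that dimension $9$ has $2\,237\,251\,040$ perfect and $7\,338\,582$ extreme lattices, and that $\Lam_9$ is the densest among them. We know of no other proof of the last assertion.

In this paper we prove that assertion, including uniqueness, without the enumeration. Throughout, the minimum of a lattice is the least \emph{squared} length of a nonzero vector, and its determinant is that of a Gram matrix.

\begin{theorem}\label{thm:main}
Every lattice $\lat\subset\RR^9$ of minimum $2$ has $\det(\lat)\ge 1$, with equality if and only if $\lat$ is isometric to $\Lam_9$.
\end{theorem}

\begin{corollary}\label{cor:main}
Up to similarity, $\Lam_9$ is the only densest lattice packing in dimension $9$, and $\gamma_9=2$.
\end{corollary}

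This is the full solution of the packing problem, but it is not all of \cite[Theorem~1]{DW}. The two counts are \emph{not} reproved here, and neither is the list of kissing numbers in~\cite[Theorem~2]{DW}. For those statements the enumeration remains the only proof we know.

The idea is to supply the step that Chaundy lacked. Take an optimal lattice of minimum $2$ and cut it orthogonally to a shortest dual vector. By Mordell's argument the section has determinant at most $2$. In dimension $8$ the only perfect form this dense is $\Elat_8$, so the section is a controlled deformation of $\Elat_8$. The next layer must lie over a point far from the section, and the minimality of the dual vector restricts where that point can be. These conditions turn out to be compatible only for $\Elat_8$ itself.

Several ingredients are borrowed. The choice of section is Mordell's~\cite{Mor}. Comparing a form with a perfect form through a trace is part of Voronoi's reduction theory~\cite{Vor}, and Mehra~\cite[\S 8.3]{Meh} recently used it, together with the census of~\cite{DW}, to bound the Berg\'e--Martinet constant in dimension $9$. Averaging a form over the vertices of a Delaunay cell is a standard device for covering problems, see for instance~\cite{Sch,AS}. What we believe to be new is Proposition~\ref{prop:rigid} and the resulting reduction to dimension $8$.

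\subsection*{Outline.}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:dense} we describe dense $8$-dimensional lattices as deformations of $\Elat_8$ and prove two matrix inequalities for them. Section~\ref{sec:holes} treats the holes of such a deformation. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:results}.

\subsection*{Computational input.}
The only machine-assisted result used is Theorem~\ref{thm:gap}, which we take from the published list of the $10\,916$ perfect forms in dimension $8$ and have not recomputed. For comparison with the cost above, the main bottleneck of that classification now takes nine hours on one core~\cite[\S 6.3]{DW}. Everything else can be checked by hand.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and quadratic forms}
For a symmetric matrix $Q$ we write $Q[v]=v^tQv$. We write $|v|$ for the Euclidean length of a vector and $\|s\|$ for the distance from a real number $s$ to $\ZZ$. The minimum of a lattice $\lat$ is denoted by $\lambda(\lat)$. For a positive definite form $P$ on $\ZZ^d$, the minimum is $\lambda(P)$ and the set of vectors attaining it is $\Min(P)$. The Hermite constant is
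\[
\gamma_d=\max_{\lat\subset\RR^d}\ \frac{\lambda(\lat)}{\det(\lat)^{1/d}},
\]
and it is classical that this maximum is attained~\cite[Chapter~2]{Mar}. The dual lattice $\lat^*$ has determinant $1/\det(\lat)$. If $w\in\lat^*$ is primitive, then $\det(\lat\cap w^\perp)=|w|^2\det(\lat)$.

\subsection{The lattices $\Elat_8$ and $\Lam_9$}\label{sub:E8}
The lattice $\Elat_8$ consists of the vectors in $\ZZ^8\cup(\ZZ+\frac12)^8$ with even coordinate sum. It is even and self-dual, and its vectors of squared length $2$ are called \emph{roots}. Its Delaunay cells tile $\RR^8$. Up to translations and automorphisms of $\Elat_8$ there are two of them, with centers $e_1=(1,0,\dots,0)$ and $(\frac56,\frac16,\dots,\frac16)$, see~\cite[Chapter~4, \S 8.1 and Chapter~21]{CS}. For a cell with center $c$ they are as follows.
\begin{itemize}
\item A \emph{cross-polytope} with vertices $c\pm f_1,\dots,c\pm f_8$, where the $f_i$ are orthonormal. The vectors $f_i\pm f_j$ with $i\ne j$ are roots.
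\item A regular \emph{simplex} with vertices $c+f_1,\dots,c+f_9$, where $|f_i|^2=\frac89$, $f_i\cdot f_j=-\frac19$ for $i\neq j$, and $\sum f_i=0$. For distinct $i,j,k$ the vectors $f_i-f_j$ and $f_i+f_j+f_k$ are roots, the latter because $3c\in\Elat_8$.
\end{itemize}
In both cases $\sum f_if_i^t=I$. Any two vertices $v,v'$ of a cell are equidistant from $c$, so
\begin{equation}\label{eq:integral}
(v-v')\cdot c=\tfrac12\bigl(|v|^2-|v'|^2\bigr)\in\ZZ .
\end{equation}
The covering radius of $\Elat_8$ is $1$, and it is attained only at the centers of the cross-polytopes.

The laminated lattice is $\Lam_9=\{(v-ne_1,n): v\in\Elat_8,\ n\in\ZZ\}$. It has minimum $2$ and determinant $1$.

\subsection{Perfect forms}
A positive definite form $P$ is \emph{perfect} if the matrices $vv^t$ with $v\in\Min(P)$ span the space of symmetric matrices. We need two published results.

\begin{theorem}[Voronoi~\cite{Vor}, see {\cite[Chapter~7]{Mar}}]\label{thm:voronoi}
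For every positive definite $d\times d$ matrix $X$ there are a perfect form $P$ and numbers $\alpha_v\ge0$ such that $X=\sum_{v\in\Min(P)}\alpha_v\,vv^t$.
\end{theorem}

\begin{theorem}[\cite{DSV,BM}]\label{thm:gap}
A perfect form in dimension $8$ with minimum $2$ and determinant at most $2$ is a Gram matrix of $\Elat_8$.
\end{theorem}

Theorem~\ref{thm:gap} is read off from the list of perfect forms of La\"ihem, Baril, Napias, Batut and Martinet~\cite{BM,NS}, which Dutour Sikiri\'c, Sch\"urmann and Vallentin proved to be complete~\cite[Theorem~1.1]{DSV}. At minimum $2$, the smallest determinant in the list after that of $\Elat_8$ is $9/4$, attained by $\Alat_8^2$. The corresponding density $0.1691$ is also the second best one met in the independent numerical search of~\cite[Table~III]{MT}.

\section{Dense lattices in dimension 8}\label{sec:dense}

\subsection{Comparison with $\Elat_8$}

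\begin{lemma}\label{lem:compare}
Let $\M$ be an $8$-dimensional lattice with $\lambda(\M)\ge2$ and $\det(\M)\le2$. Then $\M$ is isometric to the group $\Elat_8$ equipped with a positive definite form $Q$ such that $\det(Q)=\det(\M)$ and $\Tr(Q^{-1})\le8$.
\end{lemma}

\begin{proof}
Let $G$ be a Gram matrix of $\M$. Apply Theorem~\ref{thm:voronoi} to $X=G^{-1}$ and scale $P$ to have minimum $2$. Then
\[
\Tr(G^{-1}P)=\sum\alpha_vP[v]\le\sum\alpha_vG[v]=\Tr(G^{-1}G)=8 .
\]
The eigenvalues of $G^{-1}P$ are positive, so $\det(P)\le\det(G)\le2$ by the AM--GM inequality. By Theorem~\ref{thm:gap} we have $P=B^tB$ for a basis $B$ of $\Elat_8$. Put $Q=(B^{-1})^tGB^{-1}$. Then $Q[Bz]=G[z]$ for $z\in\ZZ^8$, $\det(Q)=\det(G)$, and $\Tr(Q^{-1})=\Tr(G^{-1}P)\le8$.
\end{proof}

\subsection{Two matrix inequalities}
In this subsection $Q$ is a positive definite $8\times8$ matrix with $\Tr(Q^{-1})\le8$, and $D=\det(Q)$. By AM--GM we have $D\ge1$, with equality only if $Q=I$.

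\begin{lemma}\label{lem:trace}
If $1<D\le2$, then $\Tr(Q-I)<\frac83(D-1)$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_8$ be the eigenvalues of $Q^{-1}$. Put $\delta=8-\sum y_i\ge0$ and $d_i=e^{y_i-1}/y_i\ge1$. Then $D=e^\delta\prod d_i$, and therefore
\begin{equation}\label{eq:two}
D-1\ge\delta+\sum_i(d_i-1),\qquad\text{while}\qquad
\Tr(Q-I)=\delta+\sum_i\frac{(1-y_i)^2}{y_i}.
\end{equation}
We compare the two sums term by term. From $d_i\le D\le2$ we get $y_i>1/(2e)>1/6$, so $z=1-y_i<5/6$. Taylor's formula and Jensen's inequality give
\[
y_i(d_i-1)=e^{-z}-1+z=z^2\int_0^1(1-s)e^{-sz}\,ds\ \ge\ \frac{z^2}{2}\,e^{-z/3}\ \ge\ \frac{(1-y_i)^2}{2e^{5/18}} .
\]
Hence $\Tr(Q-I)\le2e^{5/18}(D-1)$ by~\eqref{eq:two}, and $2e^{5/18}<2.65<\frac83$.
\end{proof}

\begin{lemma}\label{lem:product}
Every random vector $r\in\RR^8$ with $|r|^2=2$ satisfies
\[
\EE\,Q[r]\cdot\EE\,Q^{-1}[r]\le4D .
\]
\end{lemma}

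\begin{proof}
In an orthonormal eigenbasis of $Q$, let $u$ be the unit vector with coordinates $u_i=(\frac12\EE\,r_i^2)^{1/2}$. Then $\EE\,Q[r]=2Q[u]$ and $\EE\,Q^{-1}[r]=2Q^{-1}[u]$. Now write $Q^{-1}$ in an orthonormal basis starting with $u$, and let $Y$ be its lower right $7\times7$ block. Cramer's rule gives $Q[u]=D\det(Y)$. The number $Q^{-1}[u]$ and the seven eigenvalues of $Y$ are positive with sum $\Tr(Q^{-1})\le8$. So $Q^{-1}[u]\det(Y)\le1$, that is, $Q[u]\,Q^{-1}[u]\le D$.
\end{proof}

\section{Holes of a deformed $\Elat_8$}\label{sec:holes}

This section proves the following statement. In the application, (a) and (b) express that a $9$-dimensional lattice has no short vectors, and (c) that its dual has none.

\begin{proposition}\label{prop:rigid}
Let $Q$ be a positive definite $8\times8$ matrix with $\Tr(Q^{-1})\le8$ and $D=\det(Q)\le2$, and let $x\in\RR^8$. Suppose that
\begin{itemize}
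\item[(a)] $Q[r]\ge2$ for every root $r$,
\item[(b)] $Q[v-x]\ge2-1/D$ for every $v\in\Elat_8$,
\item[(c)] $Q^{-1}[r]\ge D\,(1-\|r\cdot x\|^2)$ for every root $r$.
\end{itemize}
Then $Q=I$.
\end{proposition}

It is enough to show that $D=1$, so we assume $1<D\le2$ and look for a contradiction. Put
\[
\rho=2-\frac1D,\qquad
\theta=\min\Bigl\{\frac{3}{4D},\ \frac1{2D-1}\Bigr\}\ \ge\ \frac13 .
\]
The minimum is given by the first term for $D\le\frac32$ and by the second for $D\ge\frac32$.

Choose a Delaunay cell of $\Elat_8$, for the standard metric, that contains $x$. After reordering the $f_i$, and changing their signs in the case of a cross-polytope, we can write
\[
x=c+\sum_i p_if_i,\qquad p_1\ge p_2\ge\dots\ge0 ,
\]
where $\sum p_i=1$ for a simplex and $\sum p_i\le1$ for a cross-polytope.

We will average (b) over two distributions on the vertices of this cell. Both times we use that a random point $V$ with mean $\mu$ satisfies
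\begin{equation}\label{eq:var}
\EE\,Q[V-z]=\EE\,Q[V-\mu]+Q[\mu-z]\qquad\text{for all }z\in\RR^8 .
\end{equation}

\subsection{The position of the hole}
The first average shows that no vertex has a large weight in $x$.

\begin{lemma}\label{lem:position}
We have $p_1\le\theta$.
\end{lemma}

\begin{proof}
Write $p=p_1$ and $v_1=c+f_1$. We may assume $p>\frac13$. Also $p<1$, since $x\notin\Elat_8$ by (b). Let $V$ be the random vertex that gives probability $p_i$ to $c+f_i$. In a cross-polytope, spread the remaining probability $\varepsilon=1-\sum p_i$ evenly over the $14$ vertices $c\pm f_j$ with $j\ge2$. Then $V$ has mean $x$, and it equals $v_1$ with probability $p$.

Let $r$ be distributed as $v_1-V$ conditioned on $V\ne v_1$. Then $r$ is always a root. By~\eqref{eq:var} and (b),
\begin{equation}\label{eq:star}
(1-p)\,\EE\,Q[r]=\EE\,Q[V-v_1]=\EE\,Q[V-x]+Q[x-v_1]\ge2\rho .
\end{equation}

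We claim that $\EE\,\|r\cdot x\|^2\le p^2$. By~\eqref{eq:integral} we have $\|r\cdot x\|\le|r\cdot(x-c)|$. In a simplex, $r=f_1-f_j$ gives $r\cdot(x-c)=p-p_j\in[0,p]$, and the claim follows. In a cross-polytope, $r=f_1\mp f_j$ gives $r\cdot(x-c)=p\mp p_j$, so
\begin{align*}
(1-p)\,\EE\,\|r\cdot x\|^2
&\le\sum_{j\ge2}\Bigl[\Bigl(p_j+\frac{\varepsilon}{14}\Bigr)(p-p_j)^2+\frac{\varepsilon}{14}(p+p_j)^2\Bigr]\\
&=(1-p)p^2+\sum_{j\ge2}p_j^2\Bigl(p_j+\frac{\varepsilon}{7}-2p\Bigr).
\end{align*}
The last sum is at most $0$ because $p_j\le p$ and $\varepsilon/7<p$. This proves the claim.

We also have $\|r\cdot x\|^2\le\frac14$. So (c) gives $\EE\,Q^{-1}[r]\ge D\max\{1-p^2,\frac34\}$, and Lemma~\ref{lem:product} gives $\EE\,Q[r]\le4/\max\{1-p^2,\frac34\}$. Substituting in~\eqref{eq:star} yields
\[
2\rho\le\frac4{1+p}\qquad\text{and}\qquad 2\rho\le\frac{16}3(1-p).
\]
The first inequality says that $p\le1/(2D-1)$, which settles the case $D\ge\frac32$. The second says that $p\le\frac14+\frac3{8D}$, which is at most $\frac3{4D}$ when $D\le\frac32$.
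\end{proof}

\subsection{The depth of the hole}
Put $H=Q-I$, $a=\Tr(H)$ and $g_i=H[f_i]$. Since $\sum f_if_i^t=I$ we have $\sum g_i=a$. Lemma~\ref{lem:trace} and $\theta\le\frac3{4D}$ give
\begin{equation}\label{eq:goal}
2+\theta a<2+\frac{2(D-1)}{D}=2\rho .
\end{equation}

\begin{lemma}\label{lem:weights}
If $0\le t_i\le\theta$ for all $i$ and $\sum t_i\le2$, then $\sum t_ig_i\le\theta a$.
\end{lemma}

\begin{proof}
By (a), $H$ is nonnegative on roots. For distinct indices we therefore have
\[
2(g_i+g_j)=H[f_i+f_j]+H[f_i-f_j]\ge0
\]
in a cross-polytope, and
\[
3(g_i+g_j+g_k)=H[f_i+f_j+f_k]+H[f_i-f_j]+H[f_i-f_k]+H[f_j-f_k]\ge0
\]
in a simplex. For this proof only, renumber so that $g_1\ge g_2\ge\cdots$. In both cases $\sum_{i>6}g_i\ge0$, and hence $g_6\ge0$. Since $\sum t_i\le2\le6\theta$,
\[
\sum_it_ig_i=\sum_it_i(g_i-g_6)+g_6\sum_it_i
\le\theta\sum_{i\le6}(g_i-g_6)+6\theta g_6
=\theta\sum_{i\le6}g_i\le\theta a .\qedhere
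\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
For the second average, let $V$ be a random vertex with mean $\frac12(x+c)$. By~\eqref{eq:var} and (b),
\begin{equation}\label{eq:mid}
\EE\,Q[V-c]=\EE\,Q[V-x]\ge\rho .
\end{equation}

\emph{Cross-polytope.} We have $p_i\le\theta$ by Lemma~\ref{lem:position}, and $\sum p_i\le2\le8\theta$. So we can choose $t_i\in[p_i,\theta]$ with $\sum t_i=2$. Let $V=c\pm f_i$ with probability $\frac14(t_i\pm p_i)$. This has the required mean, so~\eqref{eq:mid} and Lemma~\ref{lem:weights} give
\[
2\rho\le\sum_it_iQ[f_i]=2+\sum_it_ig_i\le2+\theta a ,
\]
contradicting~\eqref{eq:goal}.

\emph{Simplex.} Let $V=c+f_i$ with probability $\frac12(p_i+\frac19)$. This has the required mean, and Lemma~\ref{lem:weights} applies to $t_i=p_i$ by Lemma~\ref{lem:position}. Thus
\begin{equation}\label{eq:simplex}
2\rho\le\sum_i\Bigl(p_i+\frac19\Bigr)\Bigl(\frac89+g_i\Bigr)\le\frac{16}9+\Bigl(\theta+\frac19\Bigr)a .
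\end{equation}
If $D\le\frac32$, then $a<2$ by Lemma~\ref{lem:trace}. The right side of~\eqref{eq:simplex} is then less than $2+\theta a$, again contradicting~\eqref{eq:goal}.

If $\frac32\le D\le2$, then $\theta=1/(2D-1)$. Moreover $6(D-1)\ge D(2D-1)$, the difference being $(2D-3)(2-D)$. Using $a<\frac83(D-1)$ we find
\begin{align*}
2\rho-\frac{16}9-\Bigl(\theta+\frac19\Bigr)a
&>\frac{2(D-1)(2D-3)}{3D(2D-1)}+\frac{14-8D}{27}\\
&\ge\frac{2D-3}{9}+\frac{14-8D}{27}=\frac{5-2D}{27}>0 ,
\end{align*}
contradicting~\eqref{eq:simplex}. Hence $D=1$ and $Q=I$.
\end{proof}

\section{Results}\label{sec:results}

It remains to check that a section of an optimal lattice satisfies the hypotheses of Proposition~\ref{prop:rigid}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lat\subset\RR^9$ be any lattice of minimum $2$ that attains $\gamma_9$, and put $\Delta=\det(\lat)$. Then $\gamma_9=2\Delta^{-1/9}$, and $\Delta\le1$ by comparison with $\Lam_9$. It suffices to show that $\lat$ is isometric to $\Lam_9$.

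Let $w$ be a shortest nonzero vector of $\lat^*$ and put $m=|w|^2$. The definition of $\gamma_9$, applied to $\lat^*$, gives $m\le\gamma_9\Delta^{-1/9}=2\Delta^{-2/9}$. The section $\M=\lat\cap w^\perp$ has minimum at least $2$, and its determinant $D=m\Delta$ satisfies
\[
D\le2\Delta^{7/9}\le2\qquad\text{and}\qquad D\le m .
\]
By Lemma~\ref{lem:compare} we may identify $\M$ with $\Elat_8$ equipped with a form $Q$ such that $\det(Q)=D$ and $\Tr(Q^{-1})\le8$.

The lattice $\lat$ is a union of translates of $\M$ in parallel hyperplanes at distance $m^{-1/2}$ from each other. So for some $x\in\RR^8$ it is isometric to $\Elat_8\oplus\ZZ$ with the form
\begin{equation}\label{eq:primal}
(v,n)\longmapsto Q[v-nx]+n^2/m .
\end{equation}
As $\Elat_8$ is self-dual, the elements of $\lat^*$ are the functionals
\[
(v,n)\longmapsto u\cdot v+kn=u\cdot(v-nx)+(k+u\cdot x)\,n,\qquad (u,k)\in\Elat_8\oplus\ZZ .
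\]
Such a functional has squared length
\begin{equation}\label{eq:dual}
Q^{-1}[u]+m\,(k+u\cdot x)^2 .
\end{equation}

The form~\eqref{eq:primal} has minimum $2$. Taking $n=0$ gives (a). Taking $n=1$ gives
\begin{equation}\label{eq:layer}
Q[v-x]\ge2-1/m\qquad\text{for all }v\in\Elat_8 ,
\end{equation}
which implies (b) because $m\ge D$. The form~\eqref{eq:dual} has minimum $m$. Taking for $u$ a root $r$ and for $k$ an integer nearest to $-r\cdot x$ gives $Q^{-1}[r]\ge m(1-\|r\cdot x\|^2)$, which implies (c).

Proposition~\ref{prop:rigid} now shows that $Q=I$. In particular $m\ge D=1$, so by~\eqref{eq:layer} the point $x$ has squared distance at least $2-1/m\ge1$ from $\Elat_8$. By Section~\ref{sub:E8} this forces $m=1$, and $x$ is the center of a cross-polytope. After applying an automorphism of $\Elat_8$ and changing $x$ by a lattice vector, we have $x=e_1$. Then~\eqref{eq:primal} is the form $|v-ne_1|^2+n^2$ of $\Lam_9$.
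\end{proof}

Corollary~\ref{cor:main} follows by scaling an arbitrary lattice to minimum $2$.

\end{document}
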